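# Orlik's conjectures on the integral monodromy and the links of quasihomogeneous singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1972 Orlik conjectured formulas for the integral monodromy of an isolated quasihomogeneous hypersurface singularity and for the integral homology of its link. We prove the conjecture on links in all cases. For every such singularity we prove the monodromy conjecture locally at each prime, over ℤ[1/2], and over ℤ after doubling the lattice. We prove it over ℤ under a 2-adic condition on the weights, which holds whenever the degree is not divisible by 8, and for all singularities in at most four variables.

## 1. Introduction

Let $f\in\mathbb C[X_1,\dots,X_n]$ be quasihomogeneous, with positive integer weights $w_i$ and degree $d$, and with an isolated critical point at $0$. Put $u_i=d/\gcd(d,w_i)$, and scale the weights so that $d=\operatorname{lcm}(u_i)$. The monodromy is $t=\operatorname{diag}(e^{2\pi\sqrt{-1}\,w_i/d})$. It generates a cyclic group $G$ of order $d$, which acts on the Milnor lattice
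$$H=\widetilde H_{n-1}(f^{-1}(1);\mathbb Z).$$

Milnor and Orlik [MO] computed the characteristic polynomial $\prod_{m\mid d}\Phi_m^{\psi(m)}$ from the weights. For $n=3$, Ebeling obtained it by Saito duality from the Poincaré series and the orbit invariants [Eb, Theorem 1]. These results determine $H\otimes\mathbb Q$. The integral question is whether the same data determine $H$. Put
$$P_j=\prod_{\psi(m)\ge j}\Phi_m,\qquad L=\bigoplus_{j\ge1}\mathbb Z[t]/(P_j).$$

**Monodromy conjecture** [Or, Conjecture 3.1]. $H\cong L$ as $\mathbb Z[t]$-modules.

**Link conjecture** [Or, Conjecture 3.2]. For $n\ge3$, the link $K_f$ satisfies $H_{n-2}(K_f;\mathbb Z)\cong\bigoplus_j\mathbb Z/P_j(1)\mathbb Z$.

The second conjecture follows from the first. It is usually written as an algorithm in the weights; see [HM, §13].

**Previous results.** Hertling and Mase [HM, HM2] proved the monodromy conjecture for chain and cycle type singularities, and showed that it is preserved by Thom–Sebastiani sums. This covers the invertible polynomials and all earlier cases. The link conjecture was also known for $n=3$ (Orlik) and $n=4$ (Galicki, using a theorem of Kollár); see [BGS, §5]. Recent applications restrict to invertible polynomials in order to use it [IK, JKPW].

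**Theorem A.** *For every $f$ and every prime $p$, there is an isomorphism $H\otimes\mathbb Z_{(p)}\cong L\otimes\mathbb Z_{(p)}$ of $\mathbb Z_{(p)}[t]$-modules. Consequently the link conjecture holds for every $f$.*

Call an integer $j\ge2$ *critical* if both $j-1$ and $j$ occur among the numbers $\operatorname{val}_2(u_1),\dots,\operatorname{val}_2(u_n)$, and at least two entries of this list are $\ge j$.

**Theorem B.**

1. *For every $f$, $H\otimes\mathbb Z[\frac12]\cong L\otimes\mathbb Z[\frac12]$.*
2. *For every $f$, $H\oplus H\cong L\oplus L$.*
3. *If at most one integer is critical, or if $n\le4$, then $H\cong L$. In particular $H\cong L$ whenever $8\nmid d$.*

Thus, for every quasihomogeneous isolated surface singularity in $\mathbb C^3$, Ebeling's formula determines the monodromy over $\mathbb Z$.

We do not settle the monodromy conjecture over $\mathbb Z$ when $n\ge5$ and two or more integers are critical. In that case we obtain Theorem A and parts 1 and 2 of Theorem B.

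**Method.** Theorem A is proved by an argument in the spirit of Smith theory. Locally at $p$, the lattice $H$ is a syzygy of the Milnor lattice of a fixed subspace. The obstruction to gluing the local isomorphisms is a determinant, controlled by the Reidemeister torsions of certain acyclic complexes. We compute these torsions from a triangulation of the Newton boundary.

**Notation.** Put $\zeta_m=e^{2\pi\sqrt{-1}/m}$. Write $a\sim b$ if $a/b\in\mathbb Q^\times$. For $\Theta\in\mathbb Q(t)^\times$, let $\operatorname{ord}_m\Theta$ and $\Theta^*(m)$ be the order and the leading coefficient of its expansion in powers of $t/\zeta_m-1$. Note that $(1-t^a)^*(m)\sim1$ if $m\mid a$. Let $\mathcal C$ be the multiplicative group generated by $-1$ and the polynomials $1-t^a$, $a\ge1$.

A *$p$-line* is the set of divisors of $d$ with a given prime-to-$p$ part. A *$p$-step* $m'\to m$ is a pair of divisors of $d$ with $m'/m=p^a$, $a\ge1$. If $m'\mid e$, let $e'$ be obtained from $e$ by lowering its $p$-adic valuation to $\operatorname{val}_p(m')-1$. Then
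$$\{l: m\mid l\mid e\}=\{l:m'\mid l\mid e\}\sqcup\{l:m\mid l\mid e'\}.\tag{1}$$

## 2. A cellular model

For $e\mid d$, let $V_e$ be the fixed space of $t^e$ and put $n_e=\dim V_e$. Its coordinates are the $X_i$ with $u_i\mid e$. The normal derivatives of $f$ vanish along $V_e$, so $f|_{V_e}$ has an isolated critical point.

Let $\mathcal V$ consist of the exponent vectors of all monomials of degree $d$ and of the monomials $X_i^{2d}$. Choose $\mathbb Q$-linearly independent real numbers $\lambda(v)$, $v\in\mathcal V$. They define a regular triangulation of the compact faces of $\operatorname{conv}(\mathcal V)+\mathbb R^n_{\ge0}$. A *face* will mean the vertex set of one of its simplices, or $\emptyset$. Faces are linearly independent, and their cones triangulate $\mathbb R^n_{\ge0}$.

By regularity there is $c>0$ with the following property. If all coordinates of $\xi\in\mathbb R^n$ are large, the $v$ for which $\langle v,\xi\rangle+\lambda(v)$ is within $c$ of the minimum form a face. Moreover, every nonempty face is the exact set of minimizers for some $\xi$ with arbitrarily large coordinates.

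Let $I(\sigma)$ be the set of variables occurring in a face $\sigma$. Call $\sigma$ *full* if $|I(\sigma)|=|\sigma|$, and a *wall* if $|I(\sigma)|=|\sigma|+1$. Since each coordinate orthant is triangulated, we have:

**(W)** A wall lies in exactly two full faces with the same variables. If $\sigma$ is full and $i\notin I(\sigma)$, exactly one full face containing $\sigma$ has variables $I(\sigma)\cup\{i\}$.

Define the compact group
$$A_\sigma=\{\theta\in(S^1)^{I(\sigma)}:\theta^v=1\text{ for }v\in\sigma\}.$$
It has dimension $|I(\sigma)|-|\sigma|$. It contains the image of $t$, which has order $l_\sigma=\operatorname{lcm}(u_i:i\in I(\sigma))$.

Let $Y_e$ be obtained by gluing the spaces $\operatorname{conv}(\sigma)\times A_\sigma$, for $\sigma\neq\emptyset$ with $l_\sigma\mid e$, along the projections $A_\sigma\to A_{\sigma'}$ for $\sigma'\subset\sigma$. Then $Y_e$ is the fixed set of $t^e$ in $Y_d$. This is a local, equivariant variant of the skeleton of [RSTZ].

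**Proposition 2.1.** *There is a $G$-isomorphism $H_*(Y_e)\cong H_*(f^{-1}(1)\cap V_e)$.*

*Proof.* We treat $e=d$; the same argument applies on each $V_e$. For small $\varepsilon>0$ put
$$y_v=\varepsilon^{\lambda(v)}X^v,\qquad \tilde f=\sum_v y_v,\qquad \|y\|=\sum_v|y_v|,\qquad \beta=\operatorname{Re}\tilde f/\|y\|.$$
For open $W\subset\mathbb C^n\setminus0$, let $\mathbf H(W)=\varprojlim_B H_*(W\cap B)$, where $B$ runs over neighbourhoods of $0$.

*Step 1.* The polynomials of degree $d$ with an isolated critical point form a nonempty Zariski open set. Since the $\lambda(v)$ are independent, this set contains the degree $d$ part of $\tilde f$ for small $\varepsilon$. For each member, Euler's relation shows that $0$ is a regular value of its real part on the unit sphere. The same then holds for $s^{-d}\tilde f(s^{w_1}X_1,\dots,s^{w_n}X_n)$ with $s>0$ small. Ehresmann's theorem gives equivariant isomorphisms
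$$\mathbf H(\{\beta>0\})\cong H_*(\{\operatorname{Re}f>0\})\cong H_*(f^{-1}(1)).$$

*Step 2.* Fix $\delta>0$. For $\varepsilon$ small and $X\ne0$ near $0$, the set $\sigma(X)=\{v:|y_v|\ge\delta\|y\|\}$ is a face. Linear independence and a partition of unity give a smooth $\mathbb C^n$-valued function $a(X)$, bounded independently of $\delta$ and $\varepsilon$, with
$$\langle a(X),v\rangle=\bar y_v/|y_v|\qquad(v\in\sigma(X)).$$
Along the flow $\dot X_i=a_iX_i$ we have $\dot y_v=|y_v|$ for these $v$. Hence
$$\dot\beta=1-\beta^2+O(\delta).$$
In bounded time the flow changes each $|X_i|$ by a bounded factor. So, given $\beta_0\in(-1,0)$ and taking $\delta$ small, the inclusion $\{\beta>0\}\subset\{\beta>\beta_0\}$ induces an isomorphism on $\mathbf H$.

*Step 3.* For $\delta<\kappa<1/|\mathcal V|$ and $0<\alpha<\pi$, let $W(\kappa,\alpha)$ be the union of the sets
$$U_v=\{|y_v|>\kappa\|y\|,\ |\arg y_v|<\alpha\}.$$
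In a small polydisc, $\bigcap_{v\in\sigma}U_v$ is nonempty exactly when $\sigma$ is a face. Shrink the variables outside $I(\sigma)$ to zero. This retracts the intersection onto the product of a convex set of values of $\log|X|$ with
$$\{\theta\in(S^1)^{I(\sigma)}:|\arg\theta^v|<\alpha\text{ for }v\in\sigma\}.$$
The inclusion of $A_\sigma$ in the latter set is a homotopy equivalence. The phase maps and these inclusions are equivariant and natural in $\sigma$. A union of open sets is the homotopy colimit of their intersections, so $\mathbf H(W(\kappa,\alpha))\cong H_*(Y_d)$, compatibly with changes of $\kappa$ and $\alpha$.

*Step 4.* Since $1+\beta=\sum_v(1+\cos\arg y_v)|y_v|/\|y\|$, we can choose constants depending only on $|\mathcal V|$ such that
$$\{\beta>0\}\subset W(\kappa_1,\alpha_1)\subset\{\beta>\beta_0\}\subset W(\kappa_2,\alpha_2).$$
Then choose $\delta$ and $\varepsilon$. Both composites of two consecutive inclusions induce isomorphisms on $\mathbf H$. Therefore all three inclusions do. ∎

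Give each $A_\sigma$ a $G$-cell structure as follows. If its identity component $A_\sigma^0$ is nontrivial, write $A_\sigma^0=S^1\times T'$ with $\langle t\rangle\cap A_\sigma^0\subset S^1$. Subdivide $S^1$ at the points of that subgroup, give the torus $T'$ its standard product cells, and translate equivariantly.

By equivariant cellular approximation, $Y_d$ is equivalent, as a $G$-space filtered by $|\sigma|$, to a complex whose cells are $\operatorname{conv}(\sigma)\times(\text{cell of }A_\sigma)$. Let $C^d$ be its augmented chain complex, shifted so that a $j$-cell of $A_\sigma$ has degree $|\sigma|+j$. Let $C^e$ be the subcomplex given by $l_\sigma\mid e$.

Each orbit of cells spans a copy of $\mathbb Z[t]/(t^{l_\sigma}-1)$. By Proposition 2.1 and Milnor's bouquet theorem [M2], the homology of $C^e$ is a lattice $H_e$ concentrated in degree $n_e$, and $H_d=H$.

Define $\psi_e$ and $P_{e,j}$ from $H_e$ as in §1. Put $s_e=(-1)^{n_e}\psi_e$ and $\Delta_e=\prod_m\Phi_m^{s_e(m)}$. If $a_l$ is the alternating count of cell orbits of length $l$, then
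$$s_e(m)=\sum_{m\mid l\mid e}a_l,\qquad\Delta_e=\prod_{l\mid e}(t^l-1)^{a_l}.\tag{2}$$

## 3. The local structure

Fix a $p$-line with prime-to-$p$ part $x$. Let $\mathcal O$ be the semilocalization of $\mathbb Z[t]$ at the maximal ideals containing $(p,\Phi_x)$. The polynomials $\Phi_{xp^i}$ lie in its Jacobson radical, and all other cyclotomic polynomials are units.

One cell from each orbit with $m\mid l_\sigma$ gives a basis of $C^e\otimes_{\mathbb Z[t]}\mathbb Q(\zeta_m)$, where $t\mapsto\zeta_m$. We use Milnor's torsion [M1, §3], with these conventions:

- Multiplication by $a$ from degree $i+1$ to degree $i$ has torsion $a^{(-1)^i}$.
- Scaling a homology basis vector in degree $i$ by $a$ multiplies the torsion by $a^{(-1)^i}$.

Suppose given an isomorphism $H_e\otimes\mathcal O\cong\bigoplus_j\mathcal O/(P_{e,j})$, with generators $h_j$. For $m$ on the line, let $T_e(m)$ be the torsion with respect to the *normalized* homology basis. This basis consists of the $h_j$ with $j\le\psi_e(m)$ if $n_e$ is even, and of the corresponding $P_{e,j}^*(m)h_j$ if $n_e$ is odd. If $m\nmid e$, then $T_e(m)=1$.

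**Proposition 3.1.** *Such isomorphisms exist for all $e$ with $x\mid e\mid d$. They can be chosen together with units $U_e\in\mathcal O^\times$ so that*
$$T_e(m)\,\Delta_e^*(m)^{\lfloor n_e/2\rfloor}\sim U_e(\zeta_m)\,T_{e/p}(m)\,\Delta_{e/p}^*(m)^{\lfloor n_{e/p}/2\rfloor}\tag{3}$$
*for all $m\mid e$ on the line. If $p\nmid e$, the right side is to be read as $U_e(\zeta_m)$.*

*Proof.* Let $B=\mathcal O/(t^e-1)$. We use induction on $\operatorname{val}_p(e)$. If $p\nmid e$, then $B$ is a principal ideal domain and $C^e\otimes\mathcal O$ is a free complex with free homology. The assertion follows from this and (2).

Let $p\mid e$, and put $n'=n_{e/p}$ and $r=n_e-n'$. If $r=0$, then $C^e=C^{e/p}$ and there is nothing to prove. Assume $r>0$.

The quotient $Q=(C^e/C^{e/p})\otimes\mathcal O$ is a bounded complex of free $B$-modules. Its homology has no $\mathbb Z$-torsion and lies in degrees $n'+1,\dots,n_e$. We can split off contractible free complexes until $Q$ itself lies in these degrees. At the lower end this uses projectivity. At the upper end it uses $\operatorname{Hom}_{\mathbb Z_{(p)}}(B,\mathbb Z_{(p)})\cong B$, which shows that an injection of a free $B$-module with torsion-free cokernel splits. The complements are free because $B$ is semilocal. We obtain an exact sequence
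$$0\to H_e\otimes\mathcal O\to Q_{n_e}\to\dots\to Q_{n'+1}\to H_{e/p}\otimes\mathcal O\to0.\tag{4}$$

By induction the last module is a sum of nonzero modules $\mathcal O/(g)$, where the $g$ form a divisibility chain. Put $g^\perp=(t^e-1)/g$. Both $g$ and $g^\perp$ lie in the radical. So the minimal $B$-resolution of $\mathcal O/(g)$ has maps $g,g^\perp,g,\dots$. Its $r$-th syzygy is $\mathcal O/(\hat g)$, where $\hat g=g$ for even $r$ and $\hat g=g^\perp$ for odd $r$.

By Nakayama's lemma, the minimal resolution is a direct summand of any free resolution. Hence (4) is the direct sum of these truncated resolutions and of complexes $B\xrightarrow{\,1\,}B$. Therefore
$$H_e\otimes\mathcal O\cong B^c\oplus\bigoplus\mathcal O/(\hat g)$$
for some $c\ge0$. The annihilators again form a divisibility chain, so up to units they are the $P_{e,j}$.

By multiplicativity of torsion, $T_e(m)/T_{e/p}(m)$ is, up to sign, the torsion of (4) at $\zeta_m$, with the end terms placed in degrees $n_e+1$ and $n'$. Passing from cells to a basis adapted to the splitting contributes the value of a unit of $B$. This unit lifts to a unit of $\mathcal O$.

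Since $g^*(m)\,(g^\perp)^*(m)\sim1$, the summand belonging to $g$ contributes $g^*(m)^{-(-1)^{n'}\kappa}$, up to $\sim$. Before normalizing the homology bases, $\kappa=\lceil r/2\rceil$ if $g(\zeta_m)\ne0$, and $\kappa=\lfloor r/2\rfloor$ otherwise. Normalization adds $1$ to $\kappa$ when $n'$ is odd and $g(\zeta_m)=0$. It subtracts $1$ when $n_e$ is odd and $\hat g(\zeta_m)=0$. In every case the result is $\lfloor n_e/2\rfloor-\lfloor n'/2\rfloor$. Replacing $\hat g$ by a unit multiple only amounts to changing its generator. Thus, for some unit $U$,
$$T_e(m)\sim U(\zeta_m)\,T_{e/p}(m)\,\Delta_{e/p}^*(m)^{\lfloor n'/2\rfloor-\lfloor n_e/2\rfloor}.$$
By (2), $\Delta_e/\Delta_{e/p}$ is a unit of $\mathcal O$ times a power of $t^e-1$. This gives (3). ∎

**Proof of Theorem A.** The ring $\mathbb Z_{(p)}[G]$ is the product of the rings $\mathcal O/(t^d-1)$ over the $p$-lines. So Proposition 3.1 gives the first assertion. The Wang sequence gives $H_{n-2}(K_f)\cong H/(t-1)H$. A finitely generated abelian group is determined by its localizations. Hence this group is isomorphic to $L/(t-1)L=\bigoplus_j\mathbb Z/P_j(1)\mathbb Z$. ∎

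We record one more local fact.

**Lemma 3.2.** *Let $m'$ lie on the line, and let $\Theta\in\mathcal C$ satisfy $\operatorname{ord}_m\Theta=0$ for all $m\mid m'$ on the line. Then there is $U\in\mathcal O^\times$ with $\Theta^*(m)\sim U(\zeta_m)$ for all these $m$.*

*Proof.* Write $\Theta=U\prod_i(1-t^{xp^i})^{c_i}$ with $U$ a unit. The hypothesis gives $c_i=0$ for $i<\operatorname{val}_p(m')$. The remaining factors have rational leading coefficients. ∎

## 4. Acyclic pairs

Call $(e,m)$ *acyclic* if $m\mid e\mid d$, $e\ne d$ and $\psi_e(m)=0$. For a step $m'\to m$ with $m'\mid e$, equations (1) and (2) give
$$s_e(m)=s_e(m')+s_{e'}(m).\tag{5}$$
So if $(e,m)$ and $(e,m')$ are acyclic, then so is $(e',m)$. Call a function $\pi$ on acyclic pairs *additive* if $\pi(e,m)=\pi(e,m')+\pi(e',m)$ in all such cases.

**Lemma 4.1.** *Fix $k\mid d$. Let $\pi$ be an additive function, with values in an abelian group, on the acyclic pairs $(e,m)$ with $k\mid m$. Then there are elements $\pi_l$ with $\pi(e,m)=\sum_{m\mid l\mid e}\pi_l$.*

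*Proof.* Fix $e$. By (5), $s_e(m)-s_e(m')$ is zero or has sign $(-1)^{n_{e'}}$. This sign depends only on $p$ and $\operatorname{val}_p(m')$. Order the exponents of $p$ by inserting each exponent above or below all smaller ones, according to this sign. Then $\psi_e$ is monotone for the product of these orders. (These are the "excellent orders" of [HM].)

It follows that any two zeros of $\psi_e$ in $\{m:k\mid m\mid e\}$ are connected by steps through zeros: move to the least element one coordinate at a time.

Now define $\pi_e$ by induction on $e$. By additivity, (1) and the induction hypothesis, the quantity
$$\pi(e,m)-\sum_{m\mid l\mid e,\ l\neq e}\pi_l$$
is unchanged under steps between zeros. Let $\pi_e$ be its constant value, or $0$ if there are no acyclic pairs to consider. ∎

### Box elements

Let $\mathcal B(\sigma)$ be the group of $b\in(\mathbb Q/\mathbb Z)^{\mathcal V}$ with $\operatorname{supp}b\subset\sigma$ and $\sum b_vv\in\mathbb Z^n$. It is the character group of $\pi_0(A_\sigma)$, via $b(\theta)=\theta^{\sum b_vv}$. Put
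$$\mathcal B_k(\sigma)=\{b\in\mathcal B(\sigma):b(t)=\zeta_k\}.$$

For full $\sigma$, the set $\mathcal B_k(\sigma)$ has $[A_\sigma:\langle t\rangle]$ elements if $k\mid l_\sigma$, and is empty otherwise. Groups of positive dimension contribute zero to the Euler characteristic, so
$$s_e(k)=\sum_{\sigma\text{ full},\ l_\sigma\mid e}(-1)^{|\sigma|}|\mathcal B_k(\sigma)|.\tag{6}$$

For $k\mid m\mid e$ define
$$\Gamma_{e,m}(k)=\sum_{\sigma\text{ full},\ m\mid l_\sigma\mid e}(-1)^{|\sigma|}\sum_{b\in\mathcal B_k(\sigma)}|\operatorname{supp}b|.$$
For $j\ge1$ define functions of $i\ge0$ by
$$\rho_{j,1}(i)=\mathbf 1_{i<j},\qquad\rho_{j,a}(i)=2\cdot\mathbf 1_{i\le j-a}-\mathbf 1_{i\le j-a+1}\quad(2\le a\le j).$$
For fixed $j$ they are linearly independent and vanish for $i\ge j$.

**Proposition 4.2.** *Let $(e,m)$ be acyclic, and write $m=2^jy$ with $y$ odd.*

1. *The product of $|\mathcal B_m(\sigma)|^{|\mathcal B_m(\sigma)|}$ over the full $\sigma$ with $m\mid l_\sigma\mid e$ is a square.*
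2. *$\Gamma_{e,m}(k)=0$ if $m/k$ is odd. If $(e,m/2^a)$ is acyclic for some $a\ge1$, then $\Gamma_{e,m}=0$ identically.*
3. *For each $x\mid y$ there are integers $c_1,\dots,c_j$, with $c_a$ even for $a\ge2$, such that $\Gamma_{e,m}(2^ix)=\sum_ac_a\rho_{j,a}(i)$ for $0\le i\le j$.*
4. *If $j\ge2$, and either $j$ is not critical or $n\le4$, then $\Gamma_{e,m}=0$.*

The proof uses the following lemma, a relative of Brieskorn's graph criterion for Brieskorn–Pham links.

**Lemma 4.3.** *Let $D_1,\dots,D_r$ be finite abelian groups. Let $Z\subset\prod D_i$ be generated by $z=(z_i)$, and let $\chi$ be a character of $Z$. Suppose that every extension of $\chi$ to $\prod D_i$ is trivial on some $D_i$. Let $\Pi$ be the set of $i$ for which $z_i$ has even order. Then one of the following holds.*

*(a) Some $D_i$ is contained in $\ker\chi$.*

*(b) $|\Pi|\ge2$. For $i\in\Pi$ we have $D_i=\langle z_i\rangle$ and $z_i^2\in\ker\chi$, and at most one of these $z_i$ has order divisible by $4$. The element $z_\Pi=\prod_{i\in\Pi}z_i$ lies in $Z$, and $\chi(z_\Pi)=(-1)^{|\Pi|-1}$.*

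*Proof.* Let $o_i$ be the order of $z_i$. Any $o_i$-th roots of unity $\xi_i$ with product $\chi(z)$ give an extension with $z_i\mapsto\xi_i$. It can be made nontrivial on $D_i$ unless $\xi_i=1$ and $D_i=\langle z_i\rangle$. We choose the $q$-primary parts of the $\xi_i$ separately for each prime $q$.

Call $q$ *private* if it divides only one $o_i$. Then the $q$-part of $z_i$ lies in $Z$, and the $q$-part of $\xi_i$ is forced.

Suppose $q$ divides several $o_i$, and pick $i_0$ with $\operatorname{val}_q(o_{i_0})$ maximal. The other $q$-parts can be chosen freely, and they determine that of $\xi_{i_0}$. We can make all of them nontrivial, with one exception: $q=2$, all other even $o_i$ are $\equiv2\pmod 4$, and the $2$-part of $\chi(z)$ is $(-1)^{|\Pi|-1}$. In the exceptional case we can make all but one of them nontrivial, and prescribe which one.

Suppose (a) fails. Then every index having only private primes can be given a nontrivial character. So the hypothesis forces the exceptional case. For each $i\in\Pi$ it also forces that $D_i=\langle z_i\rangle$, that all odd primes dividing $o_i$ are private, and that $\chi$ is trivial on the odd part of $z_i$. This gives (b). ∎

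### Proof of Proposition 4.2

**A positive decomposition.** The function $|I(\sigma)|-|\sigma|$ is nonnegative and submodular. So the full subfaces of a face are closed under union and intersection.

Let $\sigma$ be full, with maximal proper full subfaces $\sigma^1,\dots,\sigma^r$. Put $\sigma^J=\bigcap_{i\in J}\sigma^i$, with $\sigma^\emptyset=\sigma$. The sets of variables $I(\sigma)\setminus I(\sigma^i)$ are pairwise disjoint; call them the *blocks* of $\sigma$. The group $D_i=\ker(A_\sigma\to A_{\sigma^i})$ moves only the $i$-th block. Since $\mathcal B(\sigma^J)=\bigcap_{i\in J}\mathcal B(\sigma^i)$, duality gives
$$A_{\sigma^J}=A_\sigma\Big/\prod_{i\in J}D_i.$$

For a function $F$ on full faces put $F^\natural(\sigma)=\sum_J(-1)^{|J|}F(\sigma^J)$. By inclusion–exclusion, $F(\sigma)$ is the sum of $F^\natural$ over the full subfaces of $\sigma$. Hence
$$\sum_\sigma(-1)^{n_e-|\sigma|}F(\sigma)=\sum_\sigma\ell_e(\sigma)F^\natural(\sigma),\qquad\ell_e(\sigma)=\sum_{\sigma'\supset\sigma}(-1)^{n_e-|\sigma'|},\tag{7}$$
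where all sums run over full faces whose variables are coordinates of $V_e$.

The number $\ell_e(\sigma)$ is the value at $1$ of the relative local $h$-polynomial of our triangulation at $\sigma$. For a geometric triangulation of a simplex, this polynomial has nonnegative coefficients (Stanley and Athanasiadis; see [At, §2.3] or [LPS, §2.1]). Thus $\ell_e(\sigma)\ge0$. Stapledon [St] used this positivity in formulas for monodromy eigenvalues.

Take $F=|\mathcal B_m|$. The left side of (7) is $\psi_e(m)=0$, and $F^\natural(\sigma)$ counts the $b\in\mathcal B_m(\sigma)$ that are nontrivial on every $D_i$. So whenever $\ell_e(\sigma)>0$ and $m\mid l_\sigma$, Lemma 4.3 applies to
$$Z=\langle t\rangle\cap\prod D_i\subset A_\sigma$$
and the restriction of the character $\chi:t\mapsto\zeta_m$.

**Reduction to cubes.** Call $F$ *admissible* if $F(\sigma)$ depends only on the sets $\mathcal B_k(\sigma)$ for $k\mid m$, and vanishes when $\mathcal B_m(\sigma)=\emptyset$. All sums considered below are sums of admissible functions. In case (a) the terms for $J$ and $J\cup\{i\}$ cancel, so $F^\natural(\sigma)=0$.

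Otherwise (b) holds, and $Z$ is the product of $\langle z_\Pi\rangle$ with a group of odd order supported outside $\Pi$. Fix $J_0$ disjoint from $\Pi$, and put $\sigma_J=\sigma^{J\cup J_0}$ for $J\subset\Pi$. The set $\mathcal B_m(\sigma_J)$ is nonempty exactly when $\chi$ is trivial on $Z\cap\prod_{i\in J\cup J_0}D_i$.

We may discard $J_0$ if $\mathcal B_m(\sigma_\emptyset)$ is empty. Otherwise all $\mathcal B_m(\sigma_J)$ are nonempty, except for $J=\Pi$ when $|\Pi|$ is even. Call the family of those $\sigma_J$ with $\mathcal B_m(\sigma_J)\neq\emptyset$ a *cube*, and call it even or odd according to $|\Pi|$.

For admissible $F$, the sum (7) is an integer combination of the cube sums $\sum_J(-1)^{|J|}F(\sigma_J)$. The coefficients do not depend on $F$.

In $\bar A=A_{\sigma_\emptyset}/\langle t^m\rangle$, each $z_i$ with $i\in\Pi$ has order at most $2$. The only subproducts lying in $\langle t\rangle$ are the empty one and $z_\Pi$. With $q=[\bar A:\langle t,z_i\ (i\in\Pi)\rangle]$, we therefore have
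$$|\mathcal B_m(\sigma_J)|=q\cdot2^{\max(|\Pi|-1-|J|,\,0)}.\tag{8}$$

**Part 1.** Work in $\mathbb Q^\times$ modulo squares. By (8), the faces with $|J|<|\Pi|-1$ contribute squares. A cube has an even number of other faces, and each contributes $q^q$.

**Part 2.** Suppose the cube is odd or $m/k$ is odd. For $b\in\mathcal B_k(\sigma_\emptyset)$, the values $b(z_i)=\pm1$, $i\in\Pi$, have product $(-1)^{|\Pi|-1}$. So at least one of them is $1$, and the contributions of $b$ to the cube sum cancel. This proves the first claim. It also shows that only even cubes contribute to $\Gamma_{e,m}$.

If $(e,m/2^a)$ is acyclic, apply Lemma 4.3 to $\chi^{2^a}$. For a face giving an even cube, (b) fails because $\chi^{2^a}(z_\Pi)=1$. Alternative (a) also fails. Indeed, a $D_i$ contained in $Z$ has odd order, so if $\chi^{2^a}$ were trivial on it, then $\chi$ would be too. Hence there are no even cubes.

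**An observation for $j\ge2$.** Let $h$ be the $2$-part of $z$. It moves a variable in each block belonging to $\Pi$, and no variable outside these blocks. Since $\chi(h)=\pm1$, it lies in the $2$-part of $\langle t^{m/2}\rangle$. It generates that $2$-part if the cube is even. Therefore:

**(H)** $h$ moves only variables with $2^j\mid u_i$. For an even cube, it moves all such variables of $\sigma$.

**Part 3.** For a face $\varphi$, let $N(\varphi)=|\mathcal B_1(\varphi)|$, and let $o(\varphi)$ be the least $o\mid m$ with $\mathcal B_{m/o}(\varphi)\ne\emptyset$. For $k\mid m$, the number $|\mathcal B_k(\varphi)|$ equals $N(\varphi)$ if $o(\varphi)$ divides $m/k$, and is zero otherwise. Since $s_e(m)=0$, equation (6) gives
$$\Gamma_{e,m}(k)=-\sum_{v\in\mathcal V}\ \sum_{\sigma\text{ full},\ m\mid l_\sigma\mid e}(-1)^{|\sigma|}|\mathcal B_k(\sigma\setminus v)|.$$

Fix a cube and a vertex $v$. Let $\theta_v\in\bar A$ be defined by $b(\theta_v)=e^{2\pi\sqrt{-1}\,b_v}$. Computed in $\bar A/\langle z_i:i\in J\rangle$, the number $N(\sigma_J\setminus v)$ is the index of $\langle t,\theta_v\rangle$, and $o(\sigma_J\setminus v)$ is the order of $\langle t\rangle\cap\langle\theta_v\rangle$.

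Choose $r\ge1$ minimal such that
$$\theta_v^r=g\prod_{i\in\Pi'}z_i\qquad\text{with }g\in\langle t\rangle,\ \Pi'\subset\Pi.$$
Then $r\mid q$. Put $\xi=\chi(g)$. There are two kinds of $J$.

- *First kind:* $J$ contains $\Pi'$ or $\Pi\setminus\Pi'$. Then $N=|\mathcal B_m(\sigma_J)|/r$, and $o$ is the order of $\xi$ or of $\chi(z_\Pi)\xi$.
- *Second kind:* all other $J$. Then $N=|\mathcal B_m(\sigma_J)|/2r$, and $o$ is the order of $\xi^2$.

Let $\mu$ be the sum of $(-1)^{|J|}N$ over the second kind. The cube sum of $|\mathcal B_m|$ is zero, so the corresponding sum over the first kind is $-2\mu$.

Take $k=2^ix$. Our pair (cube, $v$) contributes only if the odd part of the order of $\xi$ divides $y/x$. In that case say that it has *type $a$*, where $2^a$ is the $2$-part of the order of $\xi$. For $a\ge2$, the cube sum of $|\mathcal B_k(\sigma\setminus v)|$ is $-\mu\rho_{j,a}(i)$. For $a\le1$, it is constant on $i<j$. Together with $\Gamma_{e,m}(2^jx)=0$, this gives the required expansion with integer coefficients.

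It remains to show that $c_a$ is even for $a\ge2$. Put $k=2^{j-a+1}x$, and let $N^+(\varphi)$ count the $b\in\mathcal B_k(\varphi)$ with $2^j\mid l_{\operatorname{supp}b}$. Define $\Omega(\varphi)\in\mathbb Z/2$ to be $N(\varphi)N^+(\varphi)$ if $\operatorname{val}_2o(\varphi)=a-1$, and $0$ otherwise.

If $\varphi$ is full and $o(\varphi)$ is even, then $2^j\nmid l_\varphi$. So $\Omega$ vanishes on full faces. By (W), each wall that occurs in the following sum occurs twice, and hence
$$\sum_{v\in\mathcal V}\ \sum_{\sigma\text{ full},\ m\mid l_\sigma\mid e}\Omega(\sigma\setminus v)=0.\tag{9}$$

We now evaluate (9) by cubes. For $J$ of the first kind, (8) shows that $N$ is even unless $|J|\ge|\Pi|-1$. In an odd cube, the $|\Pi|+1$ remaining faces have the same sets $\mathcal B_{k'}$ for all $k'\mid m$, so their terms cancel. In an even cube, any $b\in\mathcal B_k$ of a remaining face is trivial on every $z_i$ with $i\in\Pi$, because $m/k$ is even. Then $N^+=0$ by (H). So the first kind contributes nothing.

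The second kind contributes only for pairs of type $a$. For these, every $b\in\mathcal B_k(\sigma_J\setminus v)$ satisfies
$$\prod_{i\in\Pi'}b(z_i)=\xi^{-m/k}=-1.$$
So $\operatorname{supp}b$ involves a variable moved by $h$. By (H), $N^+=N$, and the contribution is $\mu$ modulo $2$. Thus (9) says exactly that $c_a$ is even.

**Part 4.** Suppose $j\ge2$ and $\sigma$ gives an even cube. By (H), each block in $\Pi$ has a variable with $\operatorname{val}_2(u_i)\ge j$. On a block where $h$ has order $2$, this valuation equals $j$.

The $2$-part of $t^{m/4}$ is not in $Z$, whose $2$-part is $\langle h\rangle$. So it moves a variable outside all blocks. That variable is fixed by $h$, and therefore has valuation $j-1$. Hence $j$ is critical.

Suppose also that $n\le4$. Since $e\ne d$, we have $n_e\le3$. So $n_e=3$ and, renaming the variables,
$$\sigma=\{X^A,\ X^aY^c,\ X^{a'}Y'^{c'}\},$$
with blocks $\{Y\}$ and $\{Y'\}$. If $a=0$, then the $Y$-component of $t$ lies in the block group of $Y$, so $h$ generates its $2$-part. This contradicts $h\in\langle t^2\rangle$. Hence $a>0$, and likewise $a'>0$.

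Thus $\sigma\setminus\{X^A\}$ is a wall. By (W) it lies in a second full face $\sigma'$ with the same variables, and $\ell_e(\sigma')=1$. The new vertex is not a power of $X$, so we may assume it involves $Y$. Then $\sigma'$ has just one block. Its group is either $A_{\sigma'}$ or the previous block group of $Y'$, and neither lies in $\langle t^m\rangle$. This contradicts Lemma 4.3. ∎

## 5. The torsion of acyclic pairs

For a wall $\varphi$, choose $a_\varphi\ge1$ such that $t^{a_\varphi}$ rotates the subdivided circle $A_\varphi^0$ by one cell. Put
$$E_{e,m}=\prod_{\varphi\text{ wall},\ m\mid l_\varphi\mid e}(1-t^{a_\varphi})^{(-1)^{|\varphi|}N(\varphi)},\qquad\omega_e(m)=\frac{T_e(m)}{E_{e,m}^*(m)}.$$
In general $\omega_e(m)$ depends on the prime $p$ used in §3. For acyclic $(e,m)$ it does not.

For $k\mid m\mid e$ define
$$\gamma_{e,m}(k)=\tfrac12\Big(\Gamma_{e,m}(k)-\min(s_e(k),0)+\min(s_e(k)-s_e(m),0)\Big)\in\tfrac12\mathbb Z.$$

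**Lemma 5.1.** *Fix a $p$-line and $m'\mid e$ on it. There are $\Psi\in\mathcal C$ and $U\in\mathcal O^\times$ such that, for all $m\mid m'$ on the line,*
$$\operatorname{ord}_m\Psi=\gamma_{e,m'}(m),\qquad\omega_e(m)\sim\frac{U(\zeta_m)\,\omega_{e'}(m)}{\Psi^*(m)}.$$
*Here $\omega_{e'}(m')=1$. In particular $\gamma_{e,m'}(m)$ is an integer.*

*Proof.* Take
$$\Psi=E_{e,m'}\,\Delta_e^{\lfloor n_e/2\rfloor}\Delta_{e'}^{-\lfloor n_{e'}/2\rfloor},$$
omitting the last factor if $p\nmid m'$. The second formula follows by iterating (3) and using (1).

For the first formula, fix a face $\tau$ with $l_\tau\mid e$, and work with faces in the variables of $V_e$. Count the pairs $(\sigma,v)$ with $\sigma\supset\tau$ full and $v\in\sigma\setminus\tau$, with sign $(-1)^{|\sigma|}$. Each $\sigma\setminus v$ is a wall or a full face, so (W) gives
$$2\sum_{\varphi\supset\tau\text{ wall}}(-1)^{|\varphi|}=(|\tau|-n_e)\sum_{\sigma\supset\tau\text{ full}}(-1)^{|\sigma|}.$$
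Sum this over the box elements $b$ with $b(t)=\zeta_m$, taking $\tau=\operatorname{supp}b$. The result is
$$2\operatorname{ord}_mE_{e,m}=\Gamma_{e,m}(m)-n_es_e(m).$$
Since $s_e(m)$ is zero or has sign $(-1)^{n_e}$, this becomes
$$2\operatorname{ord}_m\big(E_{e,m}\Delta_e^{\lfloor n_e/2\rfloor}\big)=\Gamma_{e,m}(m)-\min(s_e(m),0).$$
Subtract the same identity for $e'$, and use (1) and (5). ∎

**Proposition 5.2.** *There are integers $c_l$, for $l\mid d$, such that every acyclic pair satisfies*
$$\omega_e(m)\sim\zeta_m^{\sum_{m\mid l\mid e}c_l}.$$

*Proof.* *Step 1: each $\omega_e(m)$ is a rational multiple of a root of unity.* Filter $C^e\otimes_{t\mapsto\zeta_m}\mathbb C$ by $|\sigma|$. We have
$$H_*(A_\sigma;\mathbb C)=\mathbb C[\pi_0A_\sigma]\otimes\Lambda^*H_1(A_\sigma^0).$$
As a basis of the first page of the spectral sequence, use the idempotents belonging to $b\in\mathcal B_m(\sigma)$, times integral bases of $\Lambda^*H_1(A_\sigma^0)$. In this basis the differential $d^1$ is rational.

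Take $k>1$ congruent to $1$ modulo $d$ and modulo all $|\pi_0A_\sigma|$. The $k$-th power maps of the groups $A_\sigma$ define a filtered $G$-map of $Y_e$. It acts on $H_j(A_\sigma)$ by $k^j$, so the higher differentials vanish. Hence the first page is exact and has rational torsion.

By multiplicativity of torsion for filtered complexes [Fr], $T_e(m)$ is a rational multiple of the product of the torsions of the $A_\sigma$, with exponents $(-1)^{|\sigma|}$. We compute these torsions.

If $\dim A_\sigma>0$, its complex is a sum of $N(\sigma)$ copies of
$$\big(\mathbb C\xrightarrow{\,1-\zeta_m^a\,}\mathbb C\big)\otimes H_*(T')$$
for some $a$. If $\zeta_m^a\ne1$, the torsion is $\pm(1-\zeta_m^a)^{N(\sigma)}$ for a wall, and $\pm1$ otherwise. If $\zeta_m^a=1$, it is rational, because the change to idempotents cancels between even and odd degrees. Up to $\sim$, these factors multiply to $E_{e,m}^*(m)$.

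If $A_\sigma$ is finite, put $N=|\mathcal B_m(\sigma)|$. The change of basis is the character table of an abelian group of order $N$, times a diagonal matrix of roots of unity. Its determinant is $N^{N/2}$ times a root of unity.

By Proposition 4.2(1), we conclude that $\omega_e(m)\sim\zeta_m^{c(e,m)}$ for some integer $c(e,m)$. This integer is well defined modulo $m^\circ=m/\gcd(m,2)$.

*Step 2: additivity.* Let $m'\to m$ be a $p$-step with $(e,m')$ and $(e,m)$ acyclic. By Proposition 4.2(2), $\gamma_{e,m'}=\frac12\Gamma_{e,m'}$ vanishes at the divisors of $m'$ on the $p$-line. Lemmas 5.1 and 3.2 give $U\in\mathcal O^\times$ and $r,r'\in\mathbb Z_{(p)}^\times$ with
$$U(\zeta_{m'})=r'\zeta_{m'}^{c(e,m')},\qquad U(\zeta_m)=r\,\zeta_m^{c(e,m)-c(e',m)}.$$

Now $U-r't^{c(e,m')}\in\Phi_{m'}\mathcal O$, and $\Phi_{m'}(\zeta_m)\in p\,\mathbb Z[\zeta_m]$. So the root of unity
$$\eta=\zeta_m^{c(e,m)-c(e',m)-c(e,m')}$$
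is congruent to an integer modulo $p$. If $\eta\ne\pm1$, then $1,\eta$ are part of an integral basis of $\mathbb Q(\eta)$, and such a congruence is impossible. Hence
$$c(e,m)\equiv c(e,m')+c(e',m)\pmod{m^\circ}.$$

*Step 3.* Fix a prime $q$. Suppose that, after subtracting sums of the required form, $c(e,m)\equiv0$ modulo $\gcd(q^{i-1},m^\circ)$ for all acyclic pairs. Then $c/q^{i-1}$ modulo $q$ is additive on the pairs with $q^i\mid m^\circ$. By Lemma 4.1 we can subtract a further sum and pass from $i-1$ to $i$. The Chinese remainder theorem finishes the proof. ∎

## 6. Proof of Theorem B

### A gluing criterion

Call a step $m'\to m$ an *edge* if $\psi(m')=\psi(m)$. Write $d'$ for $e'$ when $e=d$. For an edge, $(d',m)$ is acyclic by (5). Put $\gamma^m=\gamma_{d,m}$. Along an edge we have
$$2\gamma^m(k)-2\gamma^{m'}(k)=\Gamma_{d',m}(k)\qquad(k\mid m).\tag{10}$$

**Proposition 6.1.** *Let $\nu\in\{1,2\}$, and let $R$ be $\mathbb Z$ or $\mathbb Z[\frac12]$. Suppose there are $\Theta_m\in\mathcal C$, for $m\mid d$, such that for every prime $p$ not invertible in $R$:*

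*(i) $\operatorname{ord}_k\Theta_m=\nu\gamma^m(k)$ whenever $m/k=p^a$ with $a\ge0$;*

*(ii) $\Theta_{m'}^*(m)\sim\Theta_m^*(m)$ for every $p$-step $m'\to m$ that is an edge.*

*Then $H^{\oplus\nu}\otimes R\cong L^{\oplus\nu}\otimes R$.*

*Proof.* Identify $H^{\oplus\nu}\otimes\mathbb Q$ with $L^{\oplus\nu}\otimes\mathbb Q$. The isomorphisms of Proposition 3.1 become elements
$$M_p=(M_p(m))_m\in\prod_m\mathrm{GL}_{\nu\psi(m)}(\mathbb Q(\zeta_m))$$
carrying $L^{\oplus\nu}_{(p)}$ onto $H^{\oplus\nu}_{(p)}$. Up to sign and a factor independent of $p$, the determinant of $M_p(m)$ is $T_d(m)^{(-1)^n\nu}$.

*Reduction to rational determinants.* Fix a $p$-line and a value $s\ge1$ taken by $\psi$ on it. Let $m'$ be the largest element of the line with $\psi(m')=s$. Put $c(m)=\sum_{m\mid l\mid d}c_l$.

For every $m$ on the line with $\psi(m)=s$, Proposition 5.2 gives $\omega_{d'}(m)\sim\zeta_m^{c(m)-c(m')}$. By (i) and Lemma 3.2, we may replace $\Psi^\nu$ in Lemma 5.1 by $\Theta_{m'}$, at the cost of a unit. Using (ii), we obtain
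$$T_d(m)^\nu\sim U_s(\zeta_m)\cdot\frac{\big(E_{d,m}^*(m)\,\zeta_m^{c(m)}\big)^\nu}{\Theta_m^*(m)}$$
with one unit $U_s\in\mathcal O^\times$ for all these $m$.

The fraction is independent of $p$. So we can remove it, together with the earlier factor, by changing the rational identification. To remove the $U_s$, compose $M_p$ with the automorphism that multiplies one summand $\mathcal O/(P_s)$ by $(U_s/U_{s-1})^{\pm1}$ for each $s$. Here undefined $U_s$ are taken to be $1$. If $R=\mathbb Z[\frac12]$, now alter the lattice at $2$ so that $M_2=1$.

We may thus assume that $r_p(m)=\det M_p(m)$ is rational for all $p$ and $m$. It is a $p$-adic unit for almost all $p$. After one more change of identification, it is a $p$-adic unit for all $p$.

*Removing the rational determinants.* We use cyclotomic units, as in Swan's treatment of cyclic groups [Sw]. By Möbius inversion, choose positive integers $b_e$ prime to $d$ such that
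$$b(m):=\prod_{m\mid e\mid d}b_e\equiv r_p(m)\pmod{d\,\mathbb Z_{(p)}}\qquad\text{for all }p\mid d.$$
Put $w=\prod_e(1-t^{eb_e})/(1-t^e)\in\mathbb Z[t]$. Then $g(m)=b(m)/w(\zeta_m)$ is a unit of $\mathbb Z[\zeta_m]$.

For every $p$, the tuple $(r_p(m)/g(m))_m$ is a unit of $\mathbb Z_{(p)}[G]$. This is clear for $p\nmid d$. For $p\mid d$ it follows from $d\prod_m\mathbb Z[\zeta_m]\subset\mathbb Z[G]$. So the same two operations reduce us to $\det M_p(m)=1$ for all $p$ and $m$.

*Conclusion.* By strong approximation, $\prod_m\mathrm{SL}_{\nu\psi(m)}(\mathbb Q(\zeta_m))$ is dense in the corresponding group of finite adèles. The stabilizer of a lattice is open. So a single rational element agrees with every $M_p$ up to an automorphism of $L^{\oplus\nu}\otimes\mathbb Z_p$. It carries one lattice onto the other. ∎

### Two families of functions

For $\eta=\sum\eta_a[a]\in\mathbb Z[\mathbb Z/d]$, put
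$$\langle\eta\rangle=\prod_{a=1}^d(1-t^a)^{\eta_a}.$$
Then $\operatorname{ord}_k\langle\eta\rangle=\sum_{k\mid a}\eta_a$ for $k\mid d$. Up to $\sim$, the value $\langle\eta\rangle^*(m)$ depends only on the image of $\eta$ in $\mathbb Z[\mathbb Z/m]$.

Write $\mathbb Z[\mathbb Z/d]$ as a tensor product over the primes dividing $d$. For $k\mid d$ put
$$S_k=\Big\langle\bigotimes_p\big([p^{\operatorname{val}_pk}]-[p^{\operatorname{val}_pk-1}]\big)\Big\rangle,$$
omitting the second term when $p\nmid k$. Then
$$\operatorname{ord}_{k'}S_k=\mathbf 1_{k'=k}\quad(k'\mid d),\qquad S_k^*(m)\sim1\ \text{ if }k\nmid m.\tag{11}$$

Let $x\mid d$ be odd and let $1\le a\le j\le\operatorname{val}_2d$. Let $\eta$ have the same odd factors as in $S_x$, and the factor $[2^{j-a}]$ at $2$. Let $\iota\in\mathbb Z/d$ have $2$-component $2^{j-1}$ and odd components $0$. Write $2_*\eta$ for the image of $\eta$ under doubling in $\mathbb Z/d$, and put
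$$R_{x,j,a}=\langle\eta+[\iota]\eta-2_*\eta\rangle.$$
Then, for odd $x'$ with $2^ix'\mid d$,
$$\operatorname{ord}_{2^ix'}R_{x,j,a}=\mathbf 1_{x'=x}\,\rho_{j,a}(i),\qquad R_{x,j,a}^*(m)\sim1\ \text{ if }x\nmid m\text{ or }\operatorname{val}_2m=j.\tag{12}$$
For the last case, use $\zeta_m^\iota=-1$ and $(1-\xi)(1+\xi)=1-\xi^2$.

### Part 1

Take
$$\Theta_m=\prod_{k\mid m,\ m/k\text{ odd}}S_k^{\lceil\gamma^m(k)\rceil}.$$
For odd $p$, condition (i) holds by (11) and the integrality statement in Lemma 5.1. Condition (ii) holds by (10), (11) and Proposition 4.2(2). Apply Proposition 6.1 with $\nu=1$ and $R=\mathbb Z[\frac12]$.

### Part 2

For acyclic $(e,m)$ with $x\mid m$, let $c_{x,j,a}(e,m)$ be the coefficient $c_a$ of Proposition 4.2(3) if $\operatorname{val}_2m=j$, and $0$ otherwise.

This function is additive. Indeed, (1) gives $\Gamma_{e,m}=\Gamma_{e,m'}+\Gamma_{e',m}$ on divisors of $m$. A $p$-step with $p$ odd preserves $\operatorname{val}_2$. For a $2$-step, $\Gamma_{e,m'}=0$ by Proposition 4.2(2).

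Lemma 4.1 and (1) therefore give integers $\alpha_{x,j,a}(m)$, for $x\mid m\mid d$, such that
$$\alpha_{x,j,a}(m)-\alpha_{x,j,a}(m')=c_{x,j,a}(d',m)$$
along every edge with $x\mid m$. For $a\ge2$ we take them even, by applying the lemma to $c_{x,j,a}/2$. We take them to be zero whenever $c_{x,j,a}$ vanishes identically.

For $2^ix\mid m$ put
$$\kappa^m(2^ix)=2\gamma^m(2^ix)-\sum_{j,a}\alpha_{x,j,a}(m)\,\rho_{j,a}(i)\in\mathbb Z.$$
By (10), $\kappa^m(k)=\kappa^{m'}(k)$ along every edge with $k\mid m$. Define
$$\Theta_m=\prod_{k\mid m}S_k^{\kappa^m(k)}\prod_{x\mid m\text{ odd}}\ \prod_{j,a}R_{x,j,a}^{\alpha_{x,j,a}(m)}.\tag{13}$$

Then $\operatorname{ord}_k\Theta_m=2\gamma^m(k)$ for all $k\mid m$. Along an edge $m'\to m$, every factor whose exponent changes has rational leading coefficient at $\zeta_m$, by (11) and (12). Apply Proposition 6.1 with $\nu=2$ and $R=\mathbb Z$.

### Part 3

By Proposition 4.2(4) and the hypothesis, $\alpha_{x,j,1}=0$ except possibly for $j=1$ and for one value $j=j_0\ge2$. Replace the exponents in (13) as follows.

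| Factor | New exponent |
|---|---|
| $S_k$ | $\lceil\kappa^m(k)/2\rceil$ |
| $R_{x,j,a}$ with $a\ge2$ | $\alpha_{x,j,a}(m)/2$ |
| $R_{x,j_0,1}$ | $\lfloor\alpha_{x,j_0,1}(m)/2\rfloor$ |
| $R_{x,1,1}$ | $\lceil(\kappa^m(x)+\alpha_{x,1,1}(m))/2\rceil-\lceil\kappa^m(x)/2\rceil$ |

Along an edge $m'\to m$, the exponent of $S_k$ is still unchanged if $k\mid m$. The exponent of $R_{x,j,a}$ is still unchanged if $x\mid m$ and $\operatorname{val}_2m\ne j$. So (ii) holds.

For every $k\mid m$ there are integers $A$ and $B$ with
$$\operatorname{ord}_k\Theta_m=\lceil A/2\rceil+\lfloor B/2\rfloor,\qquad A+B=2\gamma^m(k).$$
Thus $\operatorname{ord}_k\Theta_m=\gamma^m(k)$ whenever $\gamma^m(k)$ is an integer. By Lemma 5.1 this includes all cases required in (i). Proposition 6.1 with $\nu=1$ and $R=\mathbb Z$ gives $H\cong L$. ∎

The hypothesis of part 3 is used only in this final rounding.
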